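# Universality of the Sine–Poisson transition for one-dimensional random band matrices

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the bulk eigenvalue statistics of $N\times N$ random band matrices of polynomially growing bandwidth $W$ across the whole localization transition. We allow both symmetry classes, general variance profiles, and arbitrary entry distributions with all moments, including Bernoulli. At every fixed bulk energy the limit is the sine process if $N/W^2\to0$ and the Poisson process if $N/W^2\to\infty$. For $N\asymp W^2$ it is a universal point process given by an explicit matrix diffusion. We also prove localization of bulk eigenvectors on the scale $W^2\log N$, with no regularity assumption on the entries.

## 1. Introduction

### 1.1. The model

Let $\mathbb F=\mathbb R$ for $\beta=1$ and $\mathbb F=\mathbb C$ for $\beta=2$. Let $W\to\infty$ with $2W\le N\le W^{C_0}$. We consider $N\times N$ matrices $H=H^*$ over $\mathbb F$ with $H_{xy}=S_{xy}^{1/2}\xi_{xy}$. The variables $\xi_{xy}$, $x\le y$, are independent and centred, and each of their moments is bounded uniformly. For $x<y$ we assume $\mathbb E|\xi_{xy}|^2=1$, and also $\mathbb E\xi_{xy}^2=0$ if $\beta=2$. The profile $S$ is symmetric, has row sums $1$, and satisfies

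$$\frac{\mathbf 1(|x-y|\le W)}{C_0W}\le S_{xy}\le \frac{C_0}{W}e^{-|x-y|/(C_0W)}.\tag{1.1}$$

We call $S$ *homogeneous* if it is a convolution with reflecting ends:

$$S_{xy}=\sum_{n\in\mathbb Z}\big[s(x-y+2nN)+s(x+y-1+2nN)\big].$$

Here $s$ is an even probability distribution on $\mathbb Z$ obeying the bounds (1.1). We write $\varsigma^2=\sum_j j^2s(j)$. Examples are the flat band and Shcherbina's profile $(1-W^2\Delta)^{-1}$ with Neumann conditions [S1], for which $\varsigma^2=2W^2$.

Fix $E\in(-2,2)$ and put $m=(-E+i\sqrt{4-E^2})/2$ and $\rho=\operatorname{Im}m/\pi$. We study the point process

$$\Xi_N=\sum_i\delta_{N\rho(\lambda_i(H)-E)}.$$

Let $\kappa_k$ be the probability that the Markov chain with transition matrix $S$, started at $1$, is at $k+1$ when it first leaves $[1,k]$. The role of Thouless' dimensionless resistance is played by

$$r_N(u)=\frac1{4-E^2}\sum_{k\le uN}\kappa_k^2,\qquad 0\le u<1.$$

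We will see that $\kappa_k\asymp1/W$ for $k\le N-W$. So if $N\asymp W^2$, then $r_N$ has Lipschitz subsequential limits.

### 1.2. The critical process

Fix $p\ge1$ and a nondecreasing Lipschitz function $r$ on $[0,1]$ with $r(0)=0$. Let $B$ be a $p\times p$ matrix of complex Brownian motions. For $\beta=2$ its entries are independent and $\mathbb E|B_{ab}(t)|^2=t$. For $\beta=1$ it is symmetric, its entries are otherwise independent, and $\mathbb E|B_{ab}(t)|^2=(1+\delta_{ab})t$. Let $Z=X+iY$, with $X,Y$ Hermitian and $Y\ge0$, solve

$$dZ=iI\,du+2\,Y^{1/2}\,dB(r(u))\,Y^{1/2},\qquad Z(0)=0.\tag{1.2}$$

Let $\{x_i\}$ be the process $\mathrm{Sine}_\beta$ of unit density, and let $\mathbf g_i$ be standard Gaussian vectors in $\mathbb F^p$. All these objects are independent. Define

$$\mathcal C=\mathrm{p.v.}\sum_i\frac{\mathbf g_i\mathbf g_i^*}{\pi x_i},\qquad A_p=X(1)+Y(1)^{1/2}\,\mathcal C\,Y(1)^{1/2},$$

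$$\Xi_{\beta,r}=\lim_{p\to\infty}\ \sum_{\mu\in\operatorname{spec}A_p\setminus\{0\}}\delta_{p/(\pi\mu)}\qquad\text{(in law)}.$$

We prove below that (1.2) is well posed and that this limit exists.

### 1.3. Results

**Theorem 1.** For every fixed $E\in(-2,2)$, the following hold in law, in the vague topology.

1. If $N/W^2\to0$, then $\Xi_N\Rightarrow\mathrm{Sine}_\beta$.
2. If $N\asymp W^2$ and $r_N\to r$ pointwise on $[0,1)$, then $\Xi_N\Rightarrow\Xi_{\beta,r}$.
3. If $N/W^2\to\infty$, then $\Xi_N$ converges to the Poisson process of intensity one.

If $S$ is homogeneous and
$$\frac{2N}{(4-E^2)\,\varsigma^2}\to\tau\in(0,\infty),$$
then case 2 holds with $r(u)=\tau u$.

For homogeneous profiles this is one-parameter scaling. The entry distribution does not affect the limit, and the energy, profile and size enter only through $\tau$. By a diagonal argument, the limits form a continuous family in $\tau\in[0,\infty]$ joining $\mathrm{Sine}_\beta$ to Poisson.

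**Theorem 2.** For all $\delta,D>0$ there is $C$ such that the following holds for large $W$, with probability at least $1-N^{-D}$. Every unit eigenvector $\psi$ with eigenvalue in $[-2+\delta,2-\delta]$ satisfies $|\psi(x)|\le N^{-D}$ outside an interval of length $CW^2\log N$.

### 1.4. Earlier work and what is new

The transition at $W^2\asymp N$ was predicted in [CMI, FM]. For the second moment of characteristic polynomials of Gaussian models, see [S1, SS1, S2]. For the two-point function, see [SS2]. The strongest earlier results are the following.

- Yau and Yin [YY] proved delocalization and sine statistics for $W^2\ge N^{1+\varepsilon}$ in a complex Gaussian block model. Erdős and Riabov [ER] treated general entries and profiles in the same range.
- Drogin [D] proved localization on the scale $W^2$ for block tridiagonal matrices whose entries have a regular density. He listed Bernoulli entries and other band structures as open problems.
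- Fan and Zou [FZ] proved Poisson statistics for a real Gaussian block model when $W^2\log N\ll N$.
- Ghosal and Remy [GR] constructed the critical limit of eigenvalues and eigenvector profiles for the complex Gaussian block ring, using its unitary invariance. They obtained sine and Poisson statistics as iterated limits.

Theorem 1 gives the first critical bulk limit for non-Gaussian entries, for real symmetric matrices, and for general profiles. It also gives both phases under the exact conjectured conditions, with no power or logarithmic gap. Case 3 and Theorem 2 are the first such results for singular entry distributions.

We treat the interval with row sums one and $N\le W^{C_0}$. We do not treat the ring, the eigenvector profiles of [GR], or the subpolynomial bandwidths allowed in [D, FZ].

### 1.5. Method and conventions

Let $\Phi$ be an independent $N\times p$ standard Gaussian matrix over $\mathbb F$. By an idea of Olshanski–Vershik [OV] and Borodin–Olshanski [BO], the matrices $\Phi^*(H-E)^{-1}\Phi$ at the single real energy $E$ determine the local statistics.

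We reveal $H$ one row at a time and replace the unrevealed part by its self-energy. This creates an absorbing front. We prove a local law near the front, however long the revealed part is (Sections 2 and 3). The quadratic form then follows (1.2) (Sections 4 and 5). Removing the absorption at the end produces $\mathcal C$ (Section 6).

The compensation by a self-energy is a spatial analogue of the flow method of [SW, YY, ER]. The equation for $|G|^2$ in Section 3 is a form of the $T$-equation of [EKYY]. The only deep external input is the fixed-energy universality of Dyson Brownian motion [LSY].

An event holds *with overwhelming probability* (w.o.p.) if it fails with probability $O(W^{-D})$ for every $D$. We write $X\prec Y$ if $|X|\le W^\varepsilon Y$ w.o.p. for every $\varepsilon>0$. We use freely the standard moment bounds for linear and quadratic forms in independent variables. Vectors are identified with diagonal matrices when convenient, and intervals are intersected with $[1,N]$. All estimates are uniform for $E$ in compact subsets of $(-2,2)$. Put

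$$\ell=\lceil\log^2W\rceil,\qquad R=\ell W,\qquad L=\ell^3W,\qquad J_k=(k-R,k].$$

Deleting the entries with $|x-y|>R$ changes $H$ by at most $e^{-c\ell}$ in norm, w.o.p. We delete them and add the lost variance to $S_{xx}$. This changes $\kappa_k$ by $O(e^{-c\ell})$, since exit times have polynomially bounded means. From now on $S$ has range $R$.

## 2. Open systems

Fix a small $\alpha>0$. An *open system* of conductance $g\in[W^\alpha,W]$ consists of a matrix $H$ on $[1,n]$, $n\le N$, and a deterministic potential $z\in\mathbb C^n$. The matrix is as above, except that the row sums of $S$ are only required to be at most $1$. We assume the following, with $c_1$ a small constant.

- The vector $w=z-E-m(1-S\mathbf 1)$ satisfies $\|w\|_\infty\le c_1$. For $x\le n-R$ we have $z_x=E$ and $w_x=0$.
- We have $-W^{-\alpha}g/W\le\operatorname{Im}z_x\le Cg/W$ for all $x$, and $\operatorname{Im}z_x\ge cg/W$ for $x>n-W/2$.
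- Either $n\ge W$ or $g=W$.

The main example is the *front at* $k\le N-W$. It is the restriction of the original matrix to $[1,k]$, with

$$z=E+m\,\mathsf t_k,\qquad \mathsf t_k(x)=\sum_{y>k}S_{xy},\qquad g=W,\qquad w=0.$$

**Lemma 2.1.** The equation $-1/M=z+SM$ has a solution with

$$|M_x-m|\le C\|w\|_\infty\min\big(1,e^{-c(n-R-x)/W}\big).\tag{2.1}$$

For $k\le n$, the operator $\mathcal M=(M^{-2}-S)|_{[1,k]}$ satisfies $|\mathcal M^{-1}_{xy}|\le C(\delta_{xy}+W^{-1}e^{-c|x-y|/W})$.

*Proof.* The spectrum of $S$, and hence of each restriction, lies in $[-1+c,1]$. For $n\ge cW$ this follows from $\langle\phi,(1+S)\phi\rangle\ge\frac12\sum S_{xy}(\phi_x+\phi_y)^2$ and the lower bound in (1.1) on blocks of length $\asymp W$. For smaller $n$ the row sums are at most $1/2$.

Since $|m|=1$ and $m^2\ne1$, we get $\|\mathcal M^{-1}\|\le C$ for every diagonal $M$ near $m$. The bound persists after conjugation by $e^{\pm cx/W}$, as in the Combes–Thomas argument. The kernel bound follows from
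$$\mathcal M^{-1}=M^2+M^2SM^2+M^2S\mathcal M^{-1}SM^2.$$
Finally, the equation for $M$ reads $(m^{-2}-S)(M-m)=w+O(|M-m|^2)$. Solve it by contraction in the supremum norm with the weight in (2.1). ∎

Put $v=\operatorname{Im}M\asymp1$. For $k\le n$ define, on $[1,k]$,

$$\Sigma^{(k)}_x=z_x+\sum_{k<y\le n}S_{xy}M_y,\qquad \eta=\operatorname{Im}\Sigma^{(k)},\qquad \mathcal A=(|M|^{-2}-S)|_{[1,k]}.$$

Also put $g_k=\min(W,\,n-k+g)$. Then $\mathcal Av=\eta$, the absorption $\eta$ is supported in $J_k$, and

$$-W^{-\alpha}g_k/W\le\eta\le Cg_k/W,\qquad \eta\ge cg_k/W\ \text{ on }(k-W/4,k].\tag{2.2}$$

A *weight at* $k$ is a deterministic real vector $\sigma$ supported in $J_k$ with $|\sigma_x|\le C/W$.

**Lemma 2.2.** For every weight $\sigma$ there are a real number $\kappa(\sigma)$ and a real vector $f$ such that

$$\mathcal Af=\sigma-\kappa(\sigma)\eta,\qquad|\kappa(\sigma)|\le\ell^C/g_k,\qquad\|f\|_\infty\le\ell^C/W,$$

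and $|f_x|\le e^{-c\ell}$ for $x\le k-L+2R$. For the front at $k$ and $\sigma_x=S_{k+1,x}$, we have $\kappa(\sigma)=\kappa_k/\operatorname{Im}m$.

*Proof.* Put $c_{xy}=v_xS_{xy}v_y$ and

$$(\mathcal N\phi)_x=v_x\mathcal A(v\phi)_x=\sum_{y\le k}c_{xy}(\phi_x-\phi_y)+v_x\eta_x\phi_x.$$

Let $\mathcal N_+$ be this operator with $\eta$ replaced by its positive part. Let $\mathcal E_I=\frac12\sum_{x,y\in I}c_{xy}(\phi_x-\phi_y)^2$, let $\bar\phi_I$ be the mean of $\phi$ on $I$, and let $I_d=(k-dW,k]$. Comparing adjacent blocks of length about $W/4$ gives, for $|I|\ge W/4$ and $d\ge1$,

$$\sum_I(\phi-\bar\phi_I)^2\le C\frac{|I|^2}{W^2}\mathcal E_I,\qquad \sum_{I_d}\phi^2\le Cd^2\frac W{g_k}\langle\phi,\mathcal N_+\phi\rangle.\tag{2.3}$$

Hence $\psi=\mathcal N_+^{-1}\mathbf 1_{I_d}\ge0$ satisfies $\|\psi\|_{\ell^2(I_{d+K})}\le C_Kd^{5/2}W^{3/2}/g_k$. Its maximum is attained in $I_d$. For a large constant $K$, the equation at that point gives
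$$\|\psi\|_\infty\le C+\tfrac12\|\psi\|_\infty+CW^{-1/2}\|\psi\|_{\ell^2(I_{d+K})}.$$
Therefore

$$\|\mathcal N_+^{-1}\mathbf 1_{I_d}\|_\infty\le Cd^3W/g_k.\tag{2.4}$$

Take $d=\ell$ and treat the negative part of $\eta$ by a Neumann series. Then $\phi=\mathcal N^{-1}(v\sigma)$ exists and $\|\phi\|_\infty\le\ell^C/g_k$. Set $\kappa(\sigma)=\phi_1$ and $f=v(\phi-\phi_1)$. This gives the equation and the last assertion. If $k<W/4$, then $g_k\asymp W$ and we are done.

Otherwise write $\sum_yc_{xy}(\phi_x-\phi_y)=b_x$. The vector $b$ is supported in $J_k$, has sum zero, and is bounded by $\ell^C/W$. Thus $\mathcal E_{[1,k]}=\langle b,\phi-\bar\phi_{J_k}\rangle$, and (2.3) gives $\mathcal E_{[1,k]}\le\ell^C/W$. On $I=(k-L,k]$ it follows that $\|\phi-\bar\phi_I\|_{\ell^2(I)}\le\ell^CW^{-1/2}$. The equation then gives $|\phi_x-\bar\phi_I|\le\ell^C/W$ whenever all neighbours of $x$ lie in $I$.

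It remains to prove the decay. Put $e_i=\mathcal E_{[1,i]}$. For $R\le i\le k-R$, multiply the equation by $\phi_x-\bar\phi_{J_i}$ and sum over $x\le i$. By Cauchy–Schwarz and (2.3),

$$e_i=-\sum_{x\le i<y}c_{xy}(\phi_x-\bar\phi_{J_i})(\phi_x-\phi_y)\le C\ell\,(e_{i+R}-e_{i-R}).$$

So $e_{i-R}\le(1-c/\ell)e_{i+R}$. Iterating about $\ell^2/2$ times shows that $\phi$ is constant on $[1,k-L+2R]$ up to $O(e^{-c\ell})$. ∎

**Lemma 2.3.** For $k\le N-W$ we have $\kappa_k\asymp1/W$. If $S$ is homogeneous, then $\kappa_k^2=(2+o(1))/\varsigma^2$ uniformly for $L<k<N-L$.

*Proof.* By (2.4), the chain spends mean time at most $Cd^3$ in $I_d$ before leaving $[1,k]$. Hence $\kappa_k\le CW^{-1}\sum_dd^3e^{-cd}\le C/W$. For the same reason, for a large constant $K$ the exit step starts in $I_K$ with probability at least $1/2$. From any point of $I_K$, the chain exits at $k+1$ within $O(K)$ steps with probability at least $c/W$, by (1.1). This proves the lower bound.

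In the homogeneous case, restrict the vector $f$ of Lemma 2.2 to $x>k-L+R$. It then solves the same equation for the $s$-walk on $(-\infty,k]\subset\mathbb Z$, with an error $O(e^{-c\ell})$ supported in $(k-L,k]$. The killed walk spends polynomial mean time there. So its probability of exiting at $k+1$, starting from $x$, is $\kappa_k+f_x+O(e^{-c\ell})$.

As $x\to-\infty$, this probability tends to $1/\mathbb E\mathsf h$ by the renewal theorem, where $\mathsf h$ is the strict ascending ladder height. The Wiener–Hopf factorization [F, Ch. XII and XVIII] reads
$$1-\hat s(\vartheta)=(1-\chi)\,|1-\mathbb Ee^{i\vartheta\mathsf h}|^2,$$
where $\chi$ is the probability that the weak ladder height is zero. The formula for the exit probability gives $\chi\le\ell^C/W$. Letting $\vartheta\to0$ gives $\varsigma^2/2=(1-\chi)(\mathbb E\mathsf h)^2$. ∎

## 3. The local law at the front

For an open system define

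$$G_k=(H|_{[1,k]}-\Sigma^{(k)})^{-1},\qquad \hat G_k=G_k\oplus\operatorname{diag}(M_x)_{k<x\le n},\qquad [a]_k^2=\operatorname{Im}a^*\hat G_ka.$$

Vectors are restricted to $[1,k]$ when $G_k$ acts on them. The Ward identity is $\operatorname{Im}G_k=G_k^*\eta G_k=G_k\eta G_k^*$.

**Proposition 3.1.** Let $(k-L)_+\le j\le k\le n$, let $a,b\in\mathbb C^n$ be deterministic, and let $\sigma$ be a weight at $k$. Then w.o.p. $G=G_k$ exists and $[a]_k^2\ge0$. Uniformly in these data,

$$a^*(\hat G_k-\hat G_j)b\prec g_k^{-1/2}[a]_j[b]_j,\tag{3.1}$$

$$\frac1W\sum_{x\in J_k}\big(|(Ga)_x|^2+|(G^*a)_x|^2\big)\prec g_k^{-1}[a]_k^2,\tag{3.2}$$

$$\sum_x\sigma_x(G_{xx}-M_x)\prec g_k^{-5/8},\tag{3.3}$$

$$b^*\big(G^*\sigma G-\kappa(\sigma)\operatorname{Im}G\big)a\prec g_k^{-9/8}[a]_k[b]_k+\frac1W\sum_{k-L<x\le k}|a_xb_x|.\tag{3.4}$$

The last bound also holds with $G\sigma G^*$ in place of $G^*\sigma G$.

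*Proof.* Fix $0<\varepsilon<\alpha/100$. Put $q_k=W^\varepsilon/g_k$ and $\Lambda_k=W^{3\varepsilon}g_k^{-1/2}$. Let $a,b$ range over the given vectors and all coordinate vectors. We prove two statements by induction on $k$.

- $(A_k)$: $G_k$ exists, and $|a^*(\hat G_k-\hat G_j)b|\le\Lambda_k[a]_j[b]_j$ for $(k-L)_+\le j<k$.
- $(B_k)$: the left side of (3.2) is at most $q_k[a]_k^2$. If $k<n$, then also $|\sum_xS_{k+1,x}(G_{xx}-M_x)|\le q_k^{1/2}$.

Both are trivial for $k=0$. At each step below, the event that all earlier statements hold and the new one fails has probability $O(W^{-D})$ for every $D$. These probabilities simply add. By the Ward identity and (2.2), $(B_j)$ implies

$$\sum_{x>j}v_x|a_x|^2\le2[a]_j^2.\tag{3.5}$$

**Step 1: the statements up to $k$ imply $(A_{k+1})$.** Write $G=G_k$, $\mu=M_{k+1}$, $\sigma_x=S_{k+1,x}$ and $\xi=(\xi_{x,k+1})_{x\le k}$. By $(A_k)$ we have $[e_x]_k\le C$ for $x\in J_k$. So $(B_k)$ gives $\|\sigma^{1/2}G\sigma^{1/2}\|_{\rm HS}^2\le Cq_k$. Hence

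$$\tilde G=(H|_{[1,k]}-\Sigma^{(k+1)})^{-1}=(G^{-1}+\mu\sigma)^{-1}$$

exists by a Neumann series. Put

$$\mathsf K=\sigma^{1/2}\tilde G\sigma^{1/2},\qquad \mathbf a=\sigma^{1/2}\tilde G^*a,\qquad\mathbf b=\sigma^{1/2}\tilde Gb.$$

Then $\|\mathsf K\|_{\rm HS}\le Cq_k^{1/2}$, $\|\mathbf a\|\le Cq_k^{1/2}[a]_k$ and $\|\mathbf b\|\le Cq_k^{1/2}[b]_k$. Schur's formula gives

$$a^*G_{k+1}b-a^*Gb=a^*(\tilde G-G)b+\frac{P}{\mu^{-1}-\theta},\tag{3.6}$$

where

$$P=(\bar a_{k+1}-\mathbf a^*\xi)(b_{k+1}-\xi^*\mathbf b),\qquad \theta=\xi^*\mathsf K\xi-\sum_{x\le k+1}S_{k+1,x}M_x-H_{k+1,k+1}.$$

By $(B_k)$ we have $\theta\prec q_k^{1/2}$, so $G_{k+1}$ exists. Also $a^*(\tilde G-G)b=-\mu\,\mathbf a^*(1-\mu\mathsf K)^{-1}\mathbf b$. Let $\mathbb E_k$ be the conditional expectation given the entries in $[1,k]^2$. Then $\mathbb E_kP=\bar a_{k+1}b_{k+1}+\mathbf a^*\mathbf b$.

Fix $j$ with $(k+1-L)_+\le j\le k$ and normalize so that $[a]_j,[b]_j\le1$. Then $[a]_i,[b]_i\le2$ for $j\le i\le k$. At each such step, (3.6) gives

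$$a^*(\hat G_{i+1}-\hat G_i)b=M_{i+1}(P-\mathbb E_iP)+O_\prec\Big(q_i^{1/2}\big(q_i^{1/2}+|a_{i+1}|\big)\big(q_i^{1/2}+|b_{i+1}|\big)\Big).$$

The martingale difference has conditional $L^r$ norm at most $C_r\big(q_i+q_i^{1/2}(|a_{i+1}|+|b_{i+1}|)\big)$. Sum over $i$, using Burkholder's inequality, (3.5), and $\sum_{i=j}^kg_i^{-3/2}\le C\ell^3g_k^{-1/2}$. The total is $O_\prec(W^{3\varepsilon/2}g_k^{-1/2})$. This proves $(A_{k+1})$.

**Step 2: $(A_k)$ and the earlier statements imply $(B_k)$.** Let $j=(k-L)_+$ and $\Lambda=\Lambda_k$, and normalize so that $[a]_j,[b]_j\le1$. Put $u=Ga$, $u'=Gb$ and $\gamma_x=G_{xx}-M_x$. For $x,y\in(j,k]$, $(A_k)$ and (3.5) give

$$|G_{xy}-M_x\delta_{xy}|+|u_x-M_xa_x|\le C\Lambda,\qquad\sum_{j<x\le k}|u_x|^2\le CL\Lambda^2,$$

and likewise for $u'$. Let $I=(j+R,k]$ if $j>0$, and $I=[1,k]$ otherwise. We claim that for deterministic $f$ supported in $I$ with $\|f\|_\infty\le1$,

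$$\sum_xf_x(\mathcal M\gamma)_x\prec L\Lambda^{5/4},\qquad\sum_xf_x\big(\mathcal A(u\bar u')-a\bar b\big)_x\prec L\Lambda^{9/4}.\tag{3.7}$$

Partition $I$ into intervals $A$ of length $\nu=\lceil\Lambda^{-1/2}\rceil$, one of which may be shorter. Since $\nu\Lambda\to0$, the block $G_{AA}$ is invertible. The Green function with $A$ removed is $G^A=G-G_{\cdot A}G_{AA}^{-1}G_{A\cdot}$. It is independent of the rows in $A$. On $(j,k]\setminus A$, its entries differ from those of $G$ by $O(\nu\Lambda^2)$.

Taking diagonal entries in $G_{AA}^{-1}=(H-\Sigma^{(k)}-HG^AH)_{AA}$ gives

$$(\mathcal M\gamma)_x=\Big[(HG^AH)_{xx}-\sum_yS_{xy}G^A_{yy}-H_{xx}\Big]+O(\nu\Lambda^2),\qquad x\in A.$$

Condition on the entries outside the rows and columns in $A$. The brackets are then independent and centred, with $L^r$ norms $O(\Lambda)$. The first sum in (3.7) is therefore $O_\prec(L\Lambda\nu^{-1/2}+L\nu\Lambda^2)$, as claimed.

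For the second sum put

$$u^A=G^Aa,\qquad\chi_x=(Hu^A)_x,\qquad\epsilon_A=\nu\Lambda(\Lambda+\|a_A\|+\|b_A\|),$$

and define $u'^A,\chi'$ from $b$ in the same way. The identities $G_{AA}^{-1}u_A=(a-\chi)_A$ and $u^A=u-G_{\cdot A}G_{AA}^{-1}u_A$ give

$$u_x/M_x=a_x-\chi_x+O(\epsilon_A)\quad(x\in A),\qquad u^A_y=u_y+O(\epsilon_A)\quad(y\in(j,k]\setminus A).\tag{3.8}$$

Since $L\Lambda^2\ge1$, we have $\sum_A\nu\epsilon_A^2\le C\Lambda^{1/2}L\Lambda^2$. Under the same conditioning, the pairs $(\chi_x,\chi_x')$, $x\in A$, are independent and centred. Their $L^r$ norms are $O(s_A)$, where $s_A=\Lambda+\epsilon_A$. Hence

$$\sum_{x\in A}f_x\Big[(a_x-\chi_x)\overline{(b_x-\chi'_x)}-a_x\bar b_x-\big(S(u^A\bar u'^A)\big)_x\Big]\prec\nu^{1/2}s_A^2+s_A(\|a_A\|+\|b_A\|).$$

The right sides sum to $O(\nu^{-1/2}L\Lambda^2)$. By Cauchy–Schwarz, the errors in (3.8) contribute $O(\Lambda^{1/4}L\Lambda^2)$. The terms $y\in A$ of $S(u\bar u')$ contribute $O(\nu W^{-1}L\Lambda^2)$. This proves (3.7). The same proof applies with $G^*$ in place of $G$.

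Apply the first bound in (3.7) to $f=\mathcal M^{-1}\sigma$, and the second to the vector $f$ of Lemma 2.2. Both vectors are $O(\ell^C/W)$. Restricting them to $I$ changes their equations by $O(e^{-c\ell})$, and only inside $(j,k]$. We obtain $\sum\sigma_x\gamma_x\prec\Lambda^{5/4}$ and

$$\sum_x\big(\sigma_x-\kappa(\sigma)\eta_x\big)u_x\bar u'_x\prec\Lambda^{9/4}+\frac1W\sum_{j<x\le k}|a_xb_x|.$$

By the Ward identity, $\sum\eta_xu_x\bar u_x'=b^*(\operatorname{Im}G)a$. For $a=b$ this is $O(1)$, by $(A_k)$ and (3.5). Now take $\sigma=W^{-1}\mathbf 1_{J_k}$ and $\sigma=S_{k+1,\cdot}$. Since $[a]_k\asymp[a]_j$, $\Lambda^{9/4}\le1/g_k$ and $\Lambda^{5/4}\le g_k^{-1/2}$, we get $(B_k)$.

This completes the induction. As $\varepsilon$ was arbitrary, (3.1)–(3.4) follow. ∎

## 4. One step of the diffusion

In this section $G_k=(H|_{[1,k]}-E-m\mathsf t_k)^{-1}$ is the Green function of the front. Put

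$$Z_k=X_k+iY_k=\Phi^*G_k\Phi,\qquad\omega_k=\frac{\kappa_k^2}{(\operatorname{Im}m)^2}=\frac{4\kappa_k^2}{4-E^2}\asymp W^{-2},$$

with $Z_0=0$ and $\omega_0=\omega_1$. We use two kinds of source.

- **(G)** $\Phi$ is $N\times p$, with independent standard Gaussian rows in an interval $\mathcal J$ and zero rows elsewhere. Put $\mathcal Y_k=Y_k+W^{3/2}I$.
- **(P)** $p=1$, $\Phi=e_x$ and $k\ge x+L$. Put $\mathcal J=\emptyset$ and $\mathcal Y_k=Y_k$.

From now on $\mathbb E_k$ also conditions on the first $k$ rows of $\Phi$. Write $\iota_k=\mathbf 1(k+1\in\mathcal J)$.

**Proposition 4.1.** Fix $D$. After an adapted modification on an event of probability $O(W^{-D})$, we have $Y_k\ge0$ and

$$Z_{k+1}-Z_k=\iota_kmI+\mathcal Y_k^{1/2}\Delta_k\mathcal Y_k^{1/2}\qquad(k<N-W).$$

Here $\|\Delta_k\|\le W^{-9/10}$ and $\mathbb E_k\Delta_k=O(W^{-21/10})$. Up to $O(W^{-21/10})$, the conditional second moments of the entries of $\Delta_k$ and their conjugates equal those of $\omega_k^{1/2}\Pi B(1)\Pi$, where $\Pi=(Y_k\mathcal Y_k^{-1})^{1/2}$.

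In case (P) we take $\Pi=1$. Let $\mathcal L$ be the generator of $dZ=Y^{1/2}dB\,Y^{1/2}$. By Taylor's formula, the proposition gives

$$\mathbb E_kF(Z_{k+1})-F(Z_k)=\iota_k\partial_{mI}F+\omega_k\mathcal LF+O(W^{-21/10}\mathfrak b_F).\tag{4.1}$$

Here $\mathfrak b_F$ bounds the first three derivatives of $\Delta\mapsto F(Z_k+\mathcal Y_k^{1/2}\Delta\mathcal Y_k^{1/2})$ on $\|\Delta\|\le2W^{-9/10}$.

*Proof.* Work first on the event $\|Y_k\|\le W^{D'}$, where $D'$ is large. Let $a=\Phi e$ and $b=\Phi e'$, with $e,e'\in\mathbb F^p$. We apply Proposition 3.1 conditionally on $\Phi$. By a polynomially fine net, the resulting bounds in terms of $e^*\mathcal Y_ke$ and $e'^*\mathcal Y_ke'$ hold for all $e,e'$ simultaneously. Normalize these two quantities to be at most $1$. Then $[a]_k,[b]_k\le1$, and $a_x,b_x\prec W^{-3/4}$ for $k-L<x\le k+1$. We use the notation of (3.6), with $\mu=m$.

*Chains without conjugation.* Let $V$ be bounded, deterministic, diagonal and supported in $J_k$. We claim that for every fixed $r\ge1$,

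$$a^*\tilde G(V\tilde G)^rb\prec W^{-1/2}.\tag{4.2}$$

For $|\zeta|\le cW^{-\alpha}$, the potential $E+m\mathsf t_k-m\sigma+\zeta V$ defines an open system on $[1,k]$ with $g=W$. Its final Green function is $\tilde G(\zeta)=(\tilde G^{-1}-\zeta V)^{-1}$.

Compare this system with the front, at time $j=(k-L)_+$. By (2.1), the self-energies differ by $O(e^{-c\ell})$, and only on $J_j$. By (3.2), this changes $a^*G_jb$ by $O(e^{-c\ell})$. The diagonal part of $\hat G_j$ contributes at most $C\sum_{j<x\le k}|a_xb_x|\prec W^{-1/2}$. So (3.1), applied to both systems, gives
$$a^*(\tilde G(\zeta)-G)b\prec W^{-1/2}.$$
A net and local Neumann series extend this bound, together with analyticity, to the whole disc. Cauchy's estimates give (4.2), since $\alpha$ is arbitrary.

*Expansion.* From (4.2) and Proposition 3.1 we get

$$\mathbf a^*\mathsf K^r\mathbf b\prec W^{-3/2-r}\quad(r\ge0),\qquad\mathbf a_x,\mathbf b_x\prec W^{-1},\qquad\mathsf K_{xy}-m\sigma_x\delta_{xy}\prec W^{-3/2},$$

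$$\theta\prec W^{-1/2},\qquad\mathbb E_k\theta\prec W^{-5/8},\qquad P\prec W^{-1},\qquad\mathbb E_kP\prec W^{-3/2}.$$

Since $G=\tilde G(m/W)$ for $V=W\sigma$, Taylor's formula in $\zeta$ gives $a^*(\tilde G-G)b=-m\,\mathbf a^*\mathbf b+O_\prec(W^{-5/2})$. Thus (3.6) becomes

$$e^*(Z_{k+1}-Z_k)e'=m(P-\mathbf a^*\mathbf b)+(m^2\theta+m^3\theta^2)P+O_\prec(W^{-5/2}).\tag{4.3}$$

*Mean.* The first term in (4.3) has conditional mean $\iota_km\,e^*e'$. In the mean of the second term, $\mathbb E_k\theta\,\mathbb E_kP$ and $\mathbb E_k\theta^2\,\mathbb E_kP$ are $O_\prec(W^{-17/8})$. It remains to bound the joint cumulants of $(\theta,P)$ and of $(\theta,\theta,P)$. Below, $c_x$ and $c_x'$ denote bounded deterministic cumulants of the entries.

The first joint cumulant equals
$$(3-\beta)\,\mathbf a^*\mathsf K\mathbf b+\sum_xc_x\mathsf K_{xx}\bar{\mathbf a}_x\mathbf b_x.$$
Replace $\mathsf K_{xx}$ by $m\sigma_x$ and use (4.2) with $V_x=c_x(W\sigma_x)^2$. This shows that it is $O_\prec(W^{-5/2})$.

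The second joint cumulant is a sum over the partitions of the six $\xi$-factors that have no singletons and connect the three quadratic forms. There are four cases.

- Pairings give multiples of $\mathbf a^*\mathsf K^2\mathbf b\prec W^{-7/2}$.
- A single block gives $O_\prec(W^{-3})$.
- Two blocks joined by a factor $\mathsf K_{xy}$ give $O_\prec(W^2\cdot W^{-3/2}\cdot W^{-1}\cdot W^{-2})=O_\prec(W^{-5/2})$.
- The remaining two-block partitions give products $(\sum c_x\mathsf K_{xx}\bar{\mathbf a}_x)(\sum c'_x\mathsf K_{xx}\mathbf b_x)$. The second factor is $m\sum c'_x\sigma_x^{3/2}(\tilde Gb)_x+O_\prec(W^{-3/2})$. This is $O_\prec(W^{-5/4})$, by (3.1) for the deterministic vector $\bar c'\sigma^{3/2}$ and by $b_x\prec W^{-3/4}$. The first factor is bounded in the same way.

So the error in the mean is $O_\prec(W^{-17/8})$.

*Second moments.* Up to $O_\prec(W^{-5/4})$, the increment equals $m(\mathbf a^*\xi\,\xi^*\mathbf b-\mathbf a^*\mathbf b)$. Its second moments are given by Wick's formula, up to fourth-cumulant terms of size $O_\prec(W^{-3})$. Contractions of the type $\mathbf a^*\mathbf b$ are $O_\prec(W^{-3/2})$. By (3.4) and Lemma 2.2, the other contractions are

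$$\mathbf a_1^*\mathbf a_2=\omega_k^{1/2}a_1^*(\operatorname{Im}G)a_2+O_\prec(W^{-9/8}),$$

and likewise for $\mathbf b_1^*\mathbf b_2$. For $\beta=1$ these exhaust the possibilities, because $\tilde G$ is symmetric and the sources are real. This gives the stated second moments.

*Modification.* Consider the first step at which one of the above bounds fails or $\|Y_k\|>W^{D'}$. From that step on, use the increments $\iota_kmI+\omega_k^{1/2}Y_k^{1/2}B_kY_k^{1/2}$. Here the $B_k$ are independent, bounded and centred, with the second moments of $B(1)$. The modified process has all the stated properties.

Apply (4.1) to $F=(\operatorname{tr}\mathcal Y)^{1/2}$. We have $\mathfrak b_F\le CF$ and $\mathcal LF=-c\operatorname{tr}(Y^2)/F^3$. So the conditional mean increment of $F$ is at most $C$ in case (G). In case (P),

$$\mathbb E_kY_{k+1}^{1/2}\le(1-cW^{-2})Y_k^{1/2},\tag{4.4}$$

and $Y_{x+L}\le C$ w.o.p. by (3.1). The maximal inequality now bounds the probability of reaching $W^{D'}$ by $W^{C-D'/2}$. ∎

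## 5. Scaling limits of the open system

Take the source (G) with $\mathcal J=[1,N]$. Put

$$n_*=(N-L)_+,\qquad Z^\circ=N^{-1}\big(Z_{n_*}+m(N-n_*)I\big).$$

**Proposition 5.1.** The matrix $(Z^\circ-\operatorname{Re}m)/\operatorname{Im}m$ converges in law. In cases 1 and 2 of Theorem 1, the limit is $Z(1)$ from (1.2), with $r=0$ in case 1. In case 3 the limit is a Hermitian matrix $X$ such that, for all $\Theta=\Theta^*$ over $\mathbb F$,

$$\mathbb Ee^{i\operatorname{tr}\Theta X}=e^{-c_\Theta},\qquad c_\Theta=\mathbb E|\mathbf g^*\Theta\mathbf g|.\tag{5.1}$$

*Proof in cases 1 and 2.* Equation (1.2) has continuous coefficients of linear growth. Any solution satisfies $\mathbb E\sup_{u'\le u}\|Y(u')-u'I\|^2\le Cu^3$. So $Y(u)/u\to I$ almost surely as $u\to0$, by Borel–Cantelli at dyadic times. After that $Y$ stays positive definite, since $\log\det Y$ has drift bounded below and bounded quadratic variation. The diffusion coefficient is smooth and homogeneous of degree one on $\{Y>0\}$. It is therefore Lipschitz on each cone of bounded condition number. This gives pathwise uniqueness.

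Now stop the discrete process when $\|Y_k\|$ exceeds $KN$, and rescale time and $Z$ by $N$. Before stopping, $\|\mathcal Y_k\|\le KN+W^{3/2}$. The jumps, the total drift error and the total covariance error are at most constant multiples of

$$N^{-1}+W^{-9/10}\|\mathcal Y\|/N,\qquad W^{-21/10}\|\mathcal Y\|,\qquad W^{-21/10}\|\mathcal Y\|^2/N,$$

respectively. All three tend to zero for $W\le N\le CW^2$. Also $\sum_{k<\min(uN,n_*)}\omega_k\to4r(u)$ uniformly. So the stopped processes are tight, and after the stated centring and normalization every limit solves the stopped martingale problem for (1.2). Letting $K\to\infty$ gives existence and convergence.

*Proof in case 3.* We may assume $p\ge2$. Put $T=N/W^2\to\infty$, and replace $Z_k$ by $(Z_k-k\operatorname{Re}m)/(W^2\operatorname{Im}m)$. Then (4.1) reads

$$\mathbb E_kF(Z_{k+1})-F(Z_k)=W^{-2}\big(\mathcal L_kF+O(W^{-1/10}\mathfrak b_F)\big),\qquad\mathcal L_k=\partial_{iI}+W^2\omega_k\mathcal L.\tag{5.2}$$

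Here $\mathfrak b_F$ may be computed with $\tilde Y=I+Y$ in place of $\mathcal Y$. Let $\Gamma$ denote the rate of quadratic variation under $\mathcal L_k$. The matrices $X$ and $Y$ have zero covariation, and

$$\Gamma(\operatorname{tr}\Theta X)=\Gamma(\operatorname{tr}\Theta Y)=a_k\operatorname{tr}(\Theta Y)^2,\qquad a_k=W^2\omega_k/\beta\asymp1.$$

*Large values of $Y$ have nearly rank one.* Let $e_2$ be the second elementary symmetric function of the eigenvalues, and put $\mathfrak e=e_2(\tilde Y)\asymp\operatorname{tr}\tilde Y+e_2(Y)$. Itô's formula gives

$$\mathcal L_ke_2(Y)=(p-1)\operatorname{tr}Y-\tfrac\beta2a_ke_2(Y).$$

For $0<\gamma<1$, concavity therefore gives

$$\mathcal L_k(\operatorname{tr}\tilde Y)^\gamma\le C-c(\operatorname{tr}\tilde Y)^\gamma,\qquad\mathcal L_k\mathfrak e^\gamma\le C(\operatorname{tr}\tilde Y)^\gamma-c\,\mathfrak e^\gamma.$$

Both functions satisfy $\mathfrak b_F\le CF$, so the error in (5.2) is absorbed. Hence

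$$\mathbb E_j\mathfrak e_k^\gamma\le C_\gamma\mathfrak e_j^\gamma\quad(j\le k),\qquad\text{and in particular}\qquad\sup_k\mathbb E\,\mathfrak e_k^\gamma\le C_\gamma.\tag{5.3}$$

*A test function.* Put

$$y=\operatorname{tr}\Theta Y,\qquad h=(y^2+\mathfrak e)^{1/2}\le C\operatorname{tr}\tilde Y,\qquad F=\exp\big((i\operatorname{tr}\Theta X-h)/T\big).$$

We have $\operatorname{tr}(\Theta Y)^2=y^2-2e_2(\Theta Y)=h^2+O(\mathfrak e)$. Also $\Gamma(\mathfrak e)=O(\mathfrak e^2)$ and $\mathcal L_k\mathfrak e=O(\mathfrak e)$. It follows that

$$\Gamma(h)=a_kh^2+O(\mathfrak e),\qquad\mathcal L_kh^2=a_kh^2+O(h+\mathfrak e),\qquad\mathcal L_kh=\frac{\mathcal L_kh^2-\Gamma(h)}{2h}=O(\mathfrak e^{1/2}).$$

The leading parts of $\Gamma(h)$ and $\Gamma(\operatorname{tr}\Theta X)$ cancel in $\mathcal L_kF$. Since $|F|\le e^{-\sqrt{\mathfrak e}/T}$,

$$\mathcal L_kF=-T^{-1}F\,\mathcal L_kh+O\big((\mathfrak e/T^2)^{2/3}\big).$$

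Moreover $\|\tilde Y^{1/2}\Theta\tilde Y^{1/2}\|\le Ch$. So $\mathfrak b_h\le Ch$ and $\mathfrak b_F\le C(h/T)^\gamma$. Choose $\gamma<1$ such that $T^{1-\gamma}W^{-1/10}\to0$. Then (5.2) and (5.3) give, uniformly in $k\le n_*$,

$$\mathbb EF_k=1-\frac1N\sum_{i<k}\mathbb E\big[F_i\,\mathcal L_ih(Y_i)\big]+o(1).\tag{5.4}$$

*Averaging.* We show that $\mathcal L_ih$ may be replaced by $c_\Theta$ in (5.4). Cut the sum into blocks $[j,j')$ of $T_0W^2$ steps, where $T_0$ is a fixed large integer. An incomplete block contributes $o(1)$. By (5.3), $\mathcal L_ih$ is bounded in $L^{4/3}$ and $\mathbb P(\|Y_j\|>K)\le CK^{-1/2}$. So the events $\{\|Y_j\|>K\}$ contribute $O(K^{-1/8})$ in total.

On $\{\|Y_j\|\le K\}$, the conditional moments of $Y_i$ and $X_i-X_j$ within the block are bounded in terms of $K$ and $T_0$. We may thus replace $F_i$ by $F_j$. By (5.2) and (5.3),

$$W^{-2}\sum_{j\le i<j'}\mathbb E_j\mathcal L_ih=\mathbb E_jh(Y_{j'})-h(Y_j)+o(1)=\mathbb E_j|\operatorname{tr}\Theta Y_{j'}|+O_K(1).\tag{5.5}$$

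Split $\Phi=\Phi'+\Phi''$ into its rows up to $j$ and its rows after $j$. Let $Y',Y''$ be the corresponding imaginary parts at time $j'$. Proposition 4.1 gives $\mathbb E_j\operatorname{tr}Y'=O_K(1)$ and $\mathbb E_j\operatorname{tr}Y''=pT_0+o(1)$. Since $\operatorname{Im}G_{j'}\ge0$,

$$\mathbb E_j\|Y_{j'}-Y''\|\le\mathbb E_j\big[\operatorname{tr}Y'+2(\operatorname{tr}Y'\operatorname{tr}Y'')^{1/2}\big]=O_K(T_0^{1/2}).$$

The conditional law of $Y''$ is invariant under conjugation by the unitary group of $\mathbb F^p$. The modifications in Proposition 4.1 affect these statements only by $o(1)$ in mean, since conditional second moments are bounded.

We may therefore average (5.5) over conjugates of $\Theta$, at a cost $O_K(T_0^{1/2})$. The second eigenvalue of $Y$ is at most $\mathfrak e^{1/2}$. So the average of $|\operatorname{tr}\Theta Y|$ is $c_\Theta\operatorname{tr}Y/p+O(\mathfrak e^{1/2})$. Hence (5.5) equals $c_\Theta T_0+O_K(T_0^{1/2})$.

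Let $W\to\infty$, then $T_0\to\infty$, then $K\to\infty$. We obtain $\mathbb EF_k=1-c_\Theta N^{-1}\sum_{i<k}\mathbb EF_i+o(1)$. By Gronwall's inequality, $\mathbb EF_{n_*}\to e^{-c_\Theta}$. Finally $Y_{n_*}/T\to0$ in probability by (5.3). This proves (5.1). ∎

## 6. Removing the absorption

Let $\mathcal B=(N-W,N]$. Moving $E$ by at most $N^{-2}$ does not affect Theorem 1. By Fubini's theorem we may therefore assume that, with probability $1-o(1)$, both $H-E$ and $H|_{\mathcal B^c}-E$ have inverses of norm at most $N^5$.

**Proposition 6.1.** If $Z^\circ\Rightarrow X+iY$, then
$$N^{-1}\Phi^*(H-E)^{-1}\Phi\Rightarrow X+Y^{1/2}\mathcal CY^{1/2},$$
with $\mathcal C$ independent of $(X,Y)$.

Throughout this section $t=W^{-0.9}$, $\varepsilon>0$ is a sufficiently small constant, and $\eta_*=W^{-1-\varepsilon}$. Let $\mathcal G$ be a $W\times W$ GOE or GUE matrix with off-diagonal variance $1/W$. Write $\langle\cdot\rangle=W^{-1}\operatorname{tr}$ and $m_{\mathsf D}(\zeta)=\langle(\mathsf D-\zeta)^{-1}\rangle$. We use the following case of [LSY, Theorem 2.2 and the remark after it].

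**Theorem (Landon–Sosoe–Yau).** Let $\mathsf D$ be deterministic, real and diagonal, with $\|\mathsf D\|\le W^C$. Suppose that $c\le\operatorname{Im}m_{\mathsf D}(\zeta)\le C$ for $|\operatorname{Re}\zeta|\le W^{-0.1}$ and $W^{-0.95}\le\operatorname{Im}\zeta\le10$. Rescale the eigenvalues of $\mathsf D+\sqrt t\,\mathcal G$ at $0$ by the density of the free convolution. Then all their correlation functions converge to those of $\mathrm{Sine}_\beta$.

**Lemma 6.2.** Let $\mathsf D=\mathsf D^*$, $U$ and $Z_{\rm out}=Z_{\rm out}^*$ be deterministic matrices over $\mathbb F$, of sizes $W\times W$, $W\times p$ and $p\times p$, with $\|\mathsf D\|,\|U\|\le W^C$. Let $Z^\circ\to X+iY$ be deterministic, with $Y^\circ=\operatorname{Im}Z^\circ\ge0$ a matrix over $\mathbb F$. Suppose that for $|\zeta|\le c$ and $\operatorname{Im}\zeta\ge W^{-0.999}$,

$$\begin{aligned}|m_{\mathsf D}(\zeta)-m|&\le C|\zeta|+W^\varepsilon(W\operatorname{Im}\zeta)^{-1/2},\\ \|Z_{\rm out}+U^*(\mathsf D-\zeta)^{-1}U-Z^\circ\|&\le W^\varepsilon\big(|\zeta|+(W\operatorname{Im}\zeta)^{-1/2}\big).\end{aligned}\tag{6.1}$$

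Put $\mathsf G(\zeta)=(\mathsf D+\sqrt t\,\mathcal G-\zeta)^{-1}$ and $\mathsf G=\mathsf G(i\eta_*)$. Then $Z_{\rm out}+U^*\mathsf GU\Rightarrow X+Y^{1/2}\mathcal CY^{1/2}$, and $\operatorname{Im}\langle\mathsf G\rangle\to0$ in probability.

*Proof.* By invariance of $\mathcal G$ we may take $\mathsf D=\operatorname{diag}(d_j)$. Steps 1 and 2 below remain valid if each $d_j$ is moved by $O(W^{-0.99})$.

**Step 1: an isotropic bound.** Put $\mathsf G_0=(\mathsf D-it)^{-1}$ and $\|x\|_{\mathsf D}^2=\operatorname{Im}x^*\mathsf G_0x$. For deterministic $x,y$ we claim that w.o.p.

$$|x^*(\mathsf G-\mathsf G_0)y|\le W^{3\varepsilon}\|x\|_{\mathsf D}\|y\|_{\mathsf D}.\tag{6.2}$$

We use the random characteristics of [SW]. Realize $\sqrt t\,\mathcal G$ as a matrix Brownian motion at time $t$, and let $\mathsf R_s$ be the resolvent at time $s$. Solve $\dot\zeta_s=-\langle\mathsf R_s(\zeta_s)\rangle$, with $\zeta_0$ in the disc $\mathcal O$ of centre $tm$ and radius $t\operatorname{Im}m/2$. Stop if $\operatorname{Im}\zeta_s$ reaches $W^{-1+\varepsilon}/2$.

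For $A\ge0$ put $F_s=\operatorname{tr}A\mathsf R_s(\zeta_s)$. By Itô's formula and the Ward identity, its drift and its rate of quadratic variation are at most

$$\frac{\operatorname{Im}F_s}{W(\operatorname{Im}\zeta_s)^2}\qquad\text{and}\qquad\frac{C(\operatorname{Im}F_s)^2}{W(\operatorname{Im}\zeta_s)^2}.$$

As long as $\operatorname{Im}\langle\mathsf R_s\rangle\ge c$, the integral of $W^{-1}(\operatorname{Im}\zeta_s)^{-2}$ is $O(W^{-\varepsilon})$. A stopping argument thus gives $F_s=F_0+o(\operatorname{Im}F_0)$ w.o.p., first for $A=I/W$ and then for $A=xx^*$. Nearby characteristics separate at rate at most $C/\operatorname{Im}\zeta_s$, hence by a polynomial factor. So a net makes these bounds simultaneous in $\zeta_0\in\mathcal O$. In particular $\zeta_s=\zeta_0-sm+o(t)$.

By Rouché's theorem, some $\zeta_0\in\mathcal O$ flows to $it\operatorname{Im}m/4$ at time $t$. Lower this target continuously to $iW^{-1+\varepsilon}$. Its preimage moves continuously, and while it lies in $\mathcal O$ it is within $t\operatorname{Im}m/3$ of the centre. So it never leaves $\mathcal O$.

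Holomorphic self-maps of the upper half-plane contract the hyperbolic metric. Hence $x^*\mathsf Gx$ is within hyperbolic distance $2\varepsilon\log W+C$ of $x^*\mathsf G_0x$. Polarization gives (6.2). In the same way, $|\langle\mathsf G(iK/W)\rangle|\le W^{3\varepsilon}$ w.o.p. for fixed $K\ge1$.

**Step 2: Gaussian sources.** By (6.1) and the monotonicity of $\eta^{\pm1}\operatorname{Im}m_{\mathsf D}(x+i\eta)$ in $\eta$, the theorem of [LSY] applies. The equation $\mathsf m=m_{\mathsf D}(t\mathsf m)$ shows that the free convolution has density $\rho+o(1)$ at $0$. So the points $x_i=W\rho\,\lambda_i(\mathsf D+\sqrt t\,\mathcal G)$ converge to $\mathrm{Sine}_\beta$.

Let $\zeta=iK/W$ and $\mathsf s=\langle\mathsf G(\zeta)\rangle$. We claim that

$$\mathsf s\to m\quad\text{in probability, as }W\to\infty\text{ and then }K\to\infty.\tag{6.3}$$

By convergence to the sine process, $\operatorname{Im}\mathsf s\ge\rho/2$ with probability tending to one in this limit. With $Q=(\mathsf D-\zeta-t\mathsf s)^{-1}$ we have
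$$\mathsf s-\langle Q\rangle=-\big\langle Q(\sqrt t\,\mathcal G+t\mathsf s)\mathsf G(\zeta)\big\rangle.$$
Multiply by a bounded Lipschitz function $\chi(\mathsf s)$ supported in $\{\operatorname{Im}\mathsf s\ge\rho/4\}$, and integrate by parts in $\mathcal G$. The leading term cancels the term $t\mathsf s$. The remaining terms are bounded by constant multiples of

$$\frac tW\|Q\|\langle|\mathsf G(\zeta)|^2\rangle,\qquad\frac{t\|Q\|+t^2\|Q\|^2}{W^2}\langle|\mathsf G(\zeta)|^3\rangle.$$

These are $O(1/K)$, since $t\|Q\|\le1/\operatorname{Im}\mathsf s$, $\|\mathsf G(\zeta)\|\le W/K$ and $\langle|\mathsf G(\zeta)|^2\rangle=W\operatorname{Im}\mathsf s/K$. On the support of $\chi$ we have $\langle Q\rangle=m+o(1)$ w.o.p., by Step 1 and (6.1). Choose $\chi$ to be $\overline{(\mathsf s-m)}/(1+|\mathsf s-m|)$ times a nonnegative cutoff in $\operatorname{Im}\mathsf s$. This proves (6.3).

Let $\mathsf V$ be an independent $W\times p$ standard Gaussian matrix divided by $(W\operatorname{Im}m)^{1/2}$. Then

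$$\mathsf V^*\mathsf G\big(iK/(W\rho)\big)\mathsf V=\sum_i\frac{\mathbf g_i\mathbf g_i^*}{\pi(x_i-iK)}.$$

By (6.3) and a conditional variance bound, this tends to $(m/\operatorname{Im}m)I$ in the same double limit. Also (6.3) shows that $\sum_{|x_i|>K'}x_i^{-2}\to0$ in probability, as $W\to\infty$ and then $K'\to\infty$. So for fixed $K$, the difference between $\mathsf V^*\mathsf G\mathsf V$ and the displayed matrix converges in law to

$$\frac1\pi\sum_i\mathbf g_i\mathbf g_i^*\Big(\frac1{x_i}-\frac1{x_i-iK}\Big),$$

summed over the sine process. As $K\to\infty$ this tends to $\mathcal C-iI$, because the variance of a linear statistic of the sine process is at most $C\|f\|_2^2$. Therefore

$$\mathsf V^*\mathsf G\mathsf V\Rightarrow\mathcal C+(\operatorname{Re}m/\operatorname{Im}m)I.\tag{6.4}$$

The same tail bound gives $\operatorname{Im}\langle\mathsf G\rangle\to0$.

**Step 3: making $\mathsf D$ piecewise constant.** Tile $[-tW^{0.01},tW^{0.01}]$ by intervals $I$ of length $\asymp W^{-0.99}$. Let $U_I$ consist of the rows $U_j$ with $d_j\in I$. Stieltjes inversion of (6.1) at height $W^{-0.995}$ gives

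$$\#\{j:d_j\in I\}=W|I|\big(\rho+O(W^{-c_2})\big),\qquad U_I^*U_I=\pi^{-1}|I|\big(Y^\circ+O(W^{-c_2})\big),\tag{6.5}$$

where $c_2>0$ does not depend on $\varepsilon$.

Move each $d_j\in I$ linearly to the mean of the eigenvalues in $I$. Let $f$ be a smooth function with bounded derivatives, and let $\mathsf Z=Z_{\rm out}+U^*\mathsf GU$. Along this motion, the derivative of $\mathbb Ef(\mathsf Z)$ is

$$-\sum_j\dot d_j\,\mathbb E\Psi_j,\qquad\Psi_j=Df(\mathsf Z)[U^*\mathsf Ge_je_j^*\mathsf GU].$$

The velocities $\dot d_j$ sum to zero in each interval. By (6.5), $\|U_j\|\le CW^{-0.495}$ for these indices. By (6.2), w.o.p.

$$|\mathsf G_{jk}|\le CW^{3\varepsilon}/t,\qquad\|e_j^*\mathsf GU\|+\|U^*\mathsf Ge_j\|\le CW^{3\varepsilon}t^{-1/2}.$$

Let $j,k$ belong to the same interval. By permutation invariance of $\mathcal G$, $\mathbb E\Psi_k$ equals $\mathbb E\Psi_j$ computed after exchanging $(d_j,U_j)$ with $(d_k,U_k)$. By the resolvent identity and the bounds just given, this exchange changes $\mathsf Z$, $t^{1/2}e_j^*\mathsf GU$ and $t^{1/2}U^*\mathsf Ge_j$ by $O(W^{C\varepsilon-0.045})$. Hence
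$$|\mathbb E\Psi_j-\mathbb E\Psi_k|\le t^{-1}W^{C\varepsilon-0.045}.$$
There are $O(tW^{1.01})$ indices, and $|\dot d_j|\le CW^{-0.99}$. So $\mathbb Ef(\mathsf Z)$ changes by $O(W^{C\varepsilon-0.025})=o(1)$. We may assume that $\mathsf D$ is constant on each group of indices.

**Step 4: rotating $U$.** Put $U'=\mathsf V(Y^\circ)^{1/2}$. W.o.p. it also satisfies (6.5), possibly with a smaller $c_2$. Two matrices of the same shape with Gram matrices $\Gamma,\Gamma'$ can be rotated to within $C\|\Gamma-\Gamma'\|^{1/2}$ of each other. So there is a unitary $O$ over $\mathbb F$, acting within the groups, such that
$$\|(OU-U')_I\|^2\le C|I|W^{-c_2}\quad\text{for all }I.$$
It commutes with $\mathsf D$ and is independent of $\mathcal G$. Replacing $U$ by $OU$ therefore preserves the law of $\mathsf Z$.

By (6.1) at $\zeta=itW^{0.01}$, the rows outside the tiled range contribute $O(W^{-0.01})$ to the squared $\mathsf D$-norms of the columns of $U$ and $U'$, w.o.p. Thus the columns of $OU-U'$ have $\mathsf D$-norm $O(W^{-c})$, with $c$ independent of $\varepsilon$. By (6.2),

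$$(OU)^*(\mathsf G-\mathsf G_0)OU=U'^*(\mathsf G-\mathsf G_0)U'+o(1).$$

Finally $Z_{\rm out}+U^*\mathsf G_0U=Z^\circ+o(1)$, and $\mathsf V^*\mathsf G_0\mathsf V\to(m/\operatorname{Im}m)I$ in probability. By (6.4), $\mathsf Z\Rightarrow X+iY+Y^{1/2}(\mathcal C-iI)Y^{1/2}$. ∎

*Proof of Proposition 6.1.* Define $H^0$ by multiplying the off-diagonal entries of $H$ in $\mathcal B\times\mathcal B$ by $(1-t/(WS_{xy}))^{1/2}$. Its profile is $S-(t/W)\mathbf 1_{\mathcal B\times\mathcal B}$. Let $H'=H^0+\sqrt t\,\mathcal G$, with $\mathcal G$ independent and acting on $\mathcal B$.

By tightness we may work on the event $\{\|Z^\circ\|\le K\}$, which does not involve the entries in $\mathcal B\times\mathcal B$. Let $H^\sharp$ be $H^0$ or any entrywise hybrid of $H$ and $H'$. Put

$$G^\sharp(\zeta)=(H^\sharp-E-\zeta\mathbf 1_{\mathcal B})^{-1},\qquad Z^\sharp=N^{-1}\Phi^*G^\sharp\Phi,\qquad\mathsf s^\sharp=W^{-1}\sum_{x\in\mathcal B}G^\sharp_{xx}.$$

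For $|\zeta|\le c$ and $\operatorname{Im}\zeta\ge W^{-1+\varepsilon}$, this is an open system with $n=N$ and $g=W\operatorname{Im}\zeta$. At time $n_*$ its self-energy agrees with that of the front up to $O(e^{-c\ell})$. So (2.1), (3.1) and (3.2) give, for $x,y\in\mathcal B$,

$$Z^\sharp(\zeta)-Z^\circ\prec|\zeta|+g^{-1/2},\qquad G^\sharp_{xy}(\zeta)=m\delta_{xy}+O(|\zeta|)+O_\prec(g^{-1/2}).\tag{6.6}$$

They also give $N^{-1/2}e_x^*G^\sharp\Phi\prec1$ and $N^{-1/2}\Phi^*G^\sharp e_x\prec1$. A net makes these bounds simultaneous in $\zeta$.

Take the Schur complement of $H^0-E$ onto $\mathcal B$. This writes $Z^0(\zeta)=Z_{\rm out}+U^*(\mathsf D-\zeta)^{-1}U$ and $\mathsf s^0=m_{\mathsf D}$. By (6.6), the hypotheses of Lemma 6.2 hold with probability $1-o(1)$. Conditioning on $(H^0,\Phi)$, we conclude that for $H^\sharp=H'$,

$$\big(Z^\sharp(i\eta_*),\ \operatorname{Im}\mathsf s^\sharp(i\eta_*)\big)\Rightarrow\big(X+Y^{1/2}\mathcal CY^{1/2},\ 0\big).\tag{6.7}$$

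We transfer (6.7) to $H$ by Lindeberg replacement, as in [TV]. Apply hyperbolic contraction between $iW^{-1+\varepsilon}$ and $i\eta_*$. It shows that all matrix elements of $G^\sharp(i\eta_*)$ between the vectors $e_x$, $x\in\mathcal B$, and the columns of $N^{-1/2}\Phi$ are $O_\prec(W^{2\varepsilon})$. By a resolvent expansion, this persists when one entry is changed by $O_\prec(W^{-1/2})$.

Now expand a smooth bounded function of the pair in (6.7) to fourth order in each entry. Off the diagonal, the first two moments of $H$ and $H'$ agree, and the next two differ by $O(tW^{-3/2})$. On the diagonal, these moments differ by $O(t/W)$. The total error is $O(W^{C\varepsilon}(tW^{1/2}+W^{-1/2}))=o(1)$. So (6.7) holds for $H$.

Finally take $H^\sharp=H$ and its Schur complement onto $\mathcal B$. An eigenvalue of this complement in $[-\eta_*,\eta_*]$ would force $\operatorname{Im}\mathsf s^\sharp(i\eta_*)\ge W^\varepsilon/2$. So with probability $1-o(1)$ there is none. The spectral decomposition then gives
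$$\|Z^\sharp(0)-Z^\sharp(i\eta_*)\|\le\sqrt2\operatorname{tr}\operatorname{Im}Z^\sharp(i\eta_*).$$
The right side tends to zero in probability, because the limit in (6.7) is Hermitian. ∎

## 7. Proofs of the theorems

The next lemma is a form of the Olshanski–Vershik correspondence.

**Lemma 7.1.** For each $N$ let $(\alpha_i)$ be a finite random real sequence, independent of the $\mathbf g_i$, and let $c_N\in\mathbb R$. Suppose that $c_NI+\sum_i\alpha_i\mathbf g_i\mathbf g_i^*\Rightarrow A_p$ for every $p$. Then the two limits in law

$$\lim_{N\to\infty}\sum_{\alpha_i\neq0}\delta_{1/(\pi\alpha_i)}\qquad\text{and}\qquad\lim_{p\to\infty}\sum_{\mu\in\operatorname{spec}A_p\setminus\{0\}}\delta_{p/(\pi\mu)}$$

exist and are equal.

*Proof.* An off-diagonal entry is a Gaussian chaos with conditional variance $\sum\alpha_i^2$. By the Paley–Zygmund inequality, $\sum\alpha_i^2$ is tight. A diagonal entry then shows that $c_N+\sum\alpha_i$ is tight.

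Suppose both are bounded by $K$, and fix $\vartheta>0$. Bernstein's inequality and a net on the sphere give
$$\Big\|\sum_{|\alpha_i|\le\vartheta}\alpha_i(\mathbf g_i\mathbf g_i^*-I)\Big\|\le C(\vartheta p+\sqrt{Kp})$$
with probability tending to one as $p\to\infty$. There are at most $K/\vartheta^2$ other indices, and their vectors $\mathbf g_i/\sqrt p$ are asymptotically orthonormal. The remaining scalar part is bounded independently of $p$.

Divide the matrix by $p$, and list its positive and negative eigenvalues by decreasing modulus, padding with zeros. By Weyl's inequality, these lists approximate the corresponding lists of the $\alpha_i$ in the supremum norm. The approximation holds in probability as $p\to\infty$, uniformly in $N$. So both sequences of laws are Cauchy on the complete separable space of pairs of null sequences, and they have the same limit. The map from this space to point measures is vaguely continuous. ∎

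**Proof of Theorem 1.** Let $x_i=N\rho(\lambda_i-E)$. By Gaussian invariance,

$$\frac{\Phi^*(H-E)^{-1}\Phi}{N\operatorname{Im}m}\overset{d}{=}\sum_i\frac{\mathbf g_i\mathbf g_i^*}{\pi x_i}.$$

Subtract $(\operatorname{Re}m/\operatorname{Im}m)I$ and apply Propositions 5.1 and 6.1. The limit is $\mathcal C$ in case 1, the matrix $A_p$ of Section 1.2 in case 2, and the matrix $X$ of (5.1) in case 3. By Lemma 7.1, $\Xi_N$ converges, and its limit is determined by these laws. This proves case 2.

Applying Lemma 7.1 to symmetric truncations of the sine process identifies the limit in case 1. For symmetric truncations of the Poisson process, the logarithm of the characteristic function tends to

$$\int_{\mathbb R}\mathbb E\Big[\cos\frac{\mathbf g^*\Theta\mathbf g}{\pi x}-1\Big]dx=-c_\Theta.$$

This agrees with (5.1), so the limit in case 3 is Poisson. The formula for $\tau$ follows from Lemma 2.3. ∎

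**Proof of Theorem 2.** Let $D'$ be large. Take $x<y$ with $y-x\ge C'W^2\log N$, and let $k=\lfloor(x+y)/2\rfloor$. For $|E|\le2-\delta$, use the front at $k$ to define

$$F_-(E)=\|\mathbf 1_{J_k}G_k^*e_x\|^2+e^{-c\ell}\|G_k^*e_x\|^2.$$

Here $e^{-c\ell}$ is the truncation error from Section 1.5. Set $F_-=\infty$ where $G_k$ does not exist. Define $F_+(E)$ in the same way from $e_y$ and the matrix on $(k,N]$, read from right to left. The functions $F_-$ and $F_+$ are independent.

By (4.4), $\operatorname{Im}(G_k)_{xx}\le N^{-2D'}$ with probability $1-O(N^{-2D'})$, provided $C'$ is large. By (4.4) and the maximal inequality, all the quantities $[e_{x'}]_i$, $i\le k$, are polynomially bounded with the same probability. Summing (3.1) then bounds $\|G_k\|$ polynomially. Together with (3.2), this gives

$$\mathbb P\big(F_\pm(E)\ge N^{-D'}\big)\le N^{-D'}\qquad\text{for each fixed }E.\tag{7.1}$$

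Write $m=e^{i\vartheta}$. Each set $\{F_\pm\ge N^{-D'}\}$ is defined by a trigonometric polynomial inequality of degree $O(N)$. It is therefore a union of $O(N)$ closed intervals. If the two sets meet, then an endpoint of one lies in the other. By independence and (7.1), this has probability $O(N^{1-D'})$.

Now let $\psi$ be a unit eigenvector of the original matrix, with eigenvalue $|\lambda|\le2-\delta$. Apply $H|_{[1,k]}-\lambda-m\mathsf t_k$ to $\psi|_{[1,k]}$. W.o.p. the result is a vector of norm at most $N$ supported in $J_k$, plus an error of norm at most $e^{-c\ell}$. Hence $|\psi(x)|^2\le CN^2F_-(\lambda)$. Likewise $|\psi(y)|^2\le CN^2F_+(\lambda)$.

So with probability $1-O(N^{3-D'})$, every such eigenvector satisfies
$$\min\big(|\psi(x)|^2,|\psi(y)|^2\big)\le CN^{2-D'}\qquad\text{whenever }|x-y|\ge C'W^2\log N.$$
Taking $D'$ large proves the theorem. ∎
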